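\documentclass[reqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{The}{Theorem}[section]
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\La}{\Lambda}
\newcommand{\vep}{\varepsilon}
\newcommand{\vph}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Span}{span}

\title[Arnold diffusion for every irreducible analytic potential]{Arnold diffusion for every irreducible analytic potential in \textit{a priori} unstable Hamiltonian systems}
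\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Arnold diffusion is known to occur for generic analytic perturbations of \textit{a priori} unstable systems. We remove the genericity assumption for a pendulum coupled to any number $m\geq2$ of rotors,
\[\mathcal H_\varepsilon(p,q,I,\varphi)=\tfrac12p^2+V(q)+\tfrac12 I\cdot QI+\varepsilon U(q,\varphi),\qquad (I,\varphi)\in\mathbb R^m\times\mathbb T^m .\]
For \emph{every} real analytic potential $U$, one of two things happens, and the Fourier support of $U$ decides which. Either the system splits as a product and has a second first integral, or there is an open set of actions of full measure in which, for all small $\varepsilon\neq0$, orbits drift in every direction allowed by the conservation of energy. In particular, every connected network of pair interactions diffuses, although first order Melnikov theory may detect no drift at all. The result on diffusion extends to time-periodic potentials, for almost every forcing frequency.
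\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine which analytic potentials produce Arnold diffusion in all directions when they couple a pendulum to an arbitrary number of rotors.

By KAM theory, most orbits of a non-degenerate nearly integrable system keep their actions almost constant forever. Arnold \cite{Ar} showed by an example that other orbits may drift by an amount independent of the size of the perturbation, and he conjectured that this is typical. For \textit{a priori} unstable systems, Chen and de la Llave \cite{CL} proved that such a drift occurs near any prescribed action for an open and dense set of analytic perturbations, and also of analytic potentials. They stress the need for criteria that can be checked on a given system, and they suggest that diffusion fails only in infinite codimension.

A generic statement does not decide the question for a given potential. Moreover, the potentials of mechanics are far from generic, because interactions are local. For the chain
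\begin{equation}\label{chain}
U=\cos(q-\vph_1)+\cos(\vph_1-\vph_2)+\dots+\cos(\vph_{m-1}-\vph_m),
\end{equation}
the Melnikov potential depends on a single angle. A homoclinic excursion changes no action at first order, and it is felt by the last rotor only at order $\vep^m$. On the other hand, some potentials must be excluded: $U$ may have a Noether symmetry, or a group of rotors may be decoupled from the rest.

We prove that these are the only exceptions. Every other analytic potential has diffusing orbits in all directions of the energy surface, on an open set of actions of full measure (Theorem \ref{main}). The exceptional potentials form an explicit countable union of linear subspaces of infinite codimension.

Let us recall the closest earlier works. In the smooth category, generic diffusion was obtained for \textit{a priori} unstable systems in \cite{CY,DLS06,Tr,DLS16,GLS}, and for convex \textit{a priori} stable systems in \cite{BKZ,Ch,KZ}, among others. In the analytic category, Delshams and Zhang \cite{DZ} strengthened \cite{CL} for one rotor, obtaining a drift of any prescribed length for generic potentials. Gelfreich and Turaev \cite{GT} and Paradela \cite{Pa} treat generic analytic perturbations of maps that already have a transverse homoclinic manifold. Delshams and Schaefer \cite{DS} analyze complete families with two harmonics, and Clarke, Fejoz and Guardia \cite{CFG} give shadowing results for systems with several time scales. Energy transfer in lattices of pendulums was obtained for specially designed couplings in \cite{KLS,GG}. Our condition on the Fourier support resembles the orthogonality condition in the integrability theorem of Kozlov and Treshchev \cite{KT}.

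We use the geometric mechanism of Gidea, de la Llave and Seara \cite{GLS}, which combines the scattering map \cite{DLS08} with Poincar\'e recurrence. There are two new ingredients.

(I) \textit{Melnikov potentials of every order.} We sort the directions of the action space by their distance $j$ from the pendulum. An excursion moves a suitably corrected action at distance $j$ by $\vep^j$ times a derivative of an explicit function $L_j$. The formula remains valid across the dense set of resonances near a Diophantine frequency. A residue of $L_j$ is a derivative of $L_{j-1}$, so non-degeneracy passes from one order to the next, much as H\"ormander's condition propagates along a chain of oscillators \cite{EPR}.

(II) \textit{Non-degeneracy without perturbing the potential.} Suppose that, at first order, no excursion decreases a certain action. We show that the Melnikov potential then has a hypersurface filled with closed ridges. Being an X-ray transform, it satisfies John's equation \cite{Jo}. This yields moment conditions of Helgason type \cite{He} between consecutive ridges, and they force a Fourier coefficient to be an entire function of the frequency. The hyperbolicity of the pendulum makes this impossible.

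\section{Setup and Main Result}

\subsection{Notation and assumptions}
Let $\T=\R/2\pi\Z$ and $m\geq2$. We consider
\begin{equation}\label{ham}
\HH_\vep=\tfrac12p^2+V(q)+h(I)+\vep U(q,\vph),\qquad (p,q,I,\vph)\in\R\times\T\times\R^m\times\T^m,
\end{equation}
under the following standing assumptions.
\begin{itemize}
\item[\bf(H1)] $V$ and $U$ are real analytic. The maximum of $V$ is attained only at $q=0$, with $V(0)=0$ and $\lambda:=\sqrt{-V''(0)}>0$.
\item[\bf(H2)] Either $h(I)=\frac12I\cdot QI$ with $Q$ symmetric and positive definite (the \emph{autonomous case}), or $h(I)=\frac12(I_1^2+\dots+I_{m-1}^2)+\nu I_m$ with $\nu\neq0$ (the \emph{time-periodic case}, where $\vph_m=\nu t$).
\end{itemize}
In both cases we put $\om(I)=\nabla h(I)$, $Q=\nabla^2h$ and $\langle k,k'\rangle=k\cdot Qk'$. The symbol $\perp$ always refers to the Euclidean product.

We split $U$ into the interaction among the rotors and the coupling to the pendulum:
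\[
g(\vph):=U(0,\vph)=\sum_{k\in\Z^m}g_ke^{\ii k\cdot\vph},\qquad
P(q,\vph):=U(q,\vph)-g(\vph)=\sum_{k\in\Z^m}P_k(q)e^{\ii k\cdot\vph}.
\]
Let $E_0=\{0\}$, $K_1=\{k:P_k\not\equiv0\}$ and $E_1=\Span K_1\subset\R^m$. For $j\geq2$ let
\[
K_j=\big\{k\notin E_{j-1}\,:\,g_k\neq0,\ \langle k,E_{j-1}\rangle\neq\{0\}\big\},\qquad E_j=E_{j-1}+\Span K_j .
\]
Thus $E_j$ consists of the directions that can be reached from the pendulum in $j$ interactions. By construction,
\begin{equation}\label{tri}
g_k\neq0,\ k\notin E_j\ \Longrightarrow\ \langle k,E_{j-1}\rangle=\{0\}.\qquad\text{In particular }\langle K_j,E_{j-2}\rangle=\{0\}.
\end{equation}
The spaces $E_j$ stabilize at a rational subspace $E=E_N$. We call $U$ \emph{irreducible} if $E=\R^m$, and \emph{reducible} otherwise.

An open set $\cG\subset\R^m$ is called a \emph{diffusion domain} if it has the following property. Let $h_0\in\R$, and let $\cK$ be a compact subset of a connected component of $\cG\cap\{h=h_0\}$. Then there are $C,\vep_0>0$ such that, for every $0<|\vep|<\vep_0$ and every sequence $I^1,I^2,\dots$ in $\cK$, there are a trajectory of $\HH_\vep$ and times $t_1<t_2<\cdots$ with
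\[
|I(t_n)-I^n|+|(p,q)(t_n)|\leq C|\vep|\qquad\text{for all }n .
\]
The restriction to a level of $h$ is forced by the conservation of energy. In the time-periodic case it does not constrain the rotor actions $I_1,\dots,I_{m-1}$.

\subsection{Main Result}
In the autonomous case, let $E'$ be the orthogonal complement of $E$ for $\langle\cdot,\cdot\rangle$. Let $\pi,\pi'$ be the projections associated with $\R^m=E\oplus E'$.

\begin{The}\label{main}
Consider the autonomous case, and let $U$ be any real analytic potential.
\begin{enumerate}
\item[\rm(i)] If $U$ is irreducible, there is a diffusion domain of full Lebesgue measure in $\R^m$.
\item[\rm(ii)] If $U$ is reducible, the system is a product: the variables $(p,q,\pi I,(k\cdot\vph)_{k\in E\cap\Z^m})$ and $(\pi'I,(k\cdot\vph)_{k\in E'\cap\Z^m})$ evolve independently, and
\[h(\pi'I)+\vep\sum_{k\in E'\cap\Z^m}g_ke^{\ii k\cdot\vph}\]
is a first integral. If $E\neq\{0\}$, there is no non-empty diffusion domain.
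\end{enumerate}
\end{The}

\begin{Rem}
The equality $E=\{0\}$ means that the pendulum is not coupled to the rotors at all. Apart from this case, irreducibility is therefore necessary and sufficient. A Noether symmetry $U(q,\vph+ta)=U(q,\vph)$ gives $E\subset a^\perp$, so it falls under (ii).
\end{Rem}

\begin{Rem}
A potential is reducible exactly when there is a proper rational subspace $F$ such that $P_k\equiv0$ for $k\notin F$, and $g_k=0$ unless $k\in F$ or $\langle k,F\rangle=\{0\}$. For each $F$ this defines a linear subspace of infinite codimension. Irreducibility follows from the non-vanishing of finitely many Fourier coefficients, so it is open even in the $C^0$ topology.
\end{Rem}

Applying (i) to the factor that contains the pendulum gives the conclusion of \cite{CL}, with an explicit condition in place of genericity.

\begin{Cor}\label{drift}
In the autonomous case, suppose that $\dim E\geq2$. For every non-empty open set $O\subset\R^m$ there are $\rho,\vep_0>0$ such that, for $0<|\vep|<\vep_0$, some trajectory satisfies $I(0)\in O$ and $\sup_{t>0}|I(t)-I(0)|\geq\rho$.
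\end{Cor}

If instead $\dim E\leq1$, the pendulum belongs to a factor with at most two degrees of freedom.

\begin{Cor}\label{network}
In the autonomous case, let $Q$ be diagonal and $U=\sum_{0\leq i<j\leq m}U_{ij}(\vph_i-\vph_j)$, where $\vph_0=q$ and the $U_{ij}$ are analytic. Join $i$ to $j$ when $U_{ij}$ is not constant. If this graph is connected, as it is for \eqref{chain}, there is a diffusion domain of full measure.
\end{Cor}

\begin{The}\label{periodic}
In the time-periodic case, let $U$ be any irreducible real analytic potential. For almost every $\nu$ there is a diffusion domain of full measure.
\end{The}

For one periodically forced rotor, the reducible potentials are those of the form $U_1(q,k\cdot\vph)+U_2(\vph_2)$ or $U_1(q,\vph_2)+U_2(\vph_1,\vph_2)$.

The scope of these results is as follows.
\begin{enumerate}
\item The potential may have infinitely many harmonics, and no transversality of the stable and unstable manifolds is assumed.
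\item The diffusion domain does not depend on $\vep$, but we do not prove that it is connected. As in \cite{CL,GLS,DZ}, we do not estimate the diffusion time.
\item Our class of Hamiltonians is narrower than that of \cite{CL}: there is one pendulum, $h$ is quadratic, and the perturbation is a potential.
\end{enumerate}

\subsection{Organization of the paper}
Section \ref{sec:mech} introduces the higher Melnikov potentials and derives diffusion from two conditions {\bf(H3a)}, {\bf(H3b)} on the frequency. Section \ref{sec:proof} proves that, for every potential, these conditions hold at almost every frequency, and deduces the main results. Appendix \ref{app} contains the facts on recurrence that we need.

\section{Scattering maps and geometric mechanism of Arnold diffusion}\label{sec:mech}

\subsection{The normally hyperbolic invariant manifold}
Let $\Phi^t$ be the flow of $\HH_\vep$. Fix a homoclinic orbit $(p^0(t),q^0(t))$ of the pendulum with $p^0>0$. For $\vep=0$ the manifold $\{p=q=0\}$ is normally hyperbolic. It is not compact, but the derivatives of the time-one map are uniformly bounded near it, and the perturbation is uniformly small. So the standard persistence theory applies (see \cite{HPS} and \cite[Appendix A]{CL}), and for small $\vep$ it gives the following.

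There is an invariant manifold $\La_\vep$, which is the graph of a map $(I,\vph)\mapsto(p,q)$ of uniform $C^1$ size $O(\vep)$. Its stable and unstable manifolds are hypersurfaces, foliated by curves $W^s(z)$ and $W^u(z)$, $z\in\La_\vep$. For fixed $T$, the arc
\[\{(p^0(-\tau),q^0(-\tau),I,\vph):|\tau|\leq T\}\]
lies in both leaves of $(0,0,I,\vph)$ when $\vep=0$. It continues to arcs of $W^s(z)$ and $W^u(z)$ that depend continuously on $(z,\vep)$. We call these arcs \emph{primary}. With $\mu=\lambda/2$ and $C=C(T)$, a point $x$ of a primary arc satisfies
\begin{equation}\label{decay}
\dist(\Phi^tx,\Phi^tz)\leq Ce^{-\mu|t|},
\end{equation}
for $t\geq0$ in the stable case and for $t\leq0$ in the unstable case.

For an open subset $B$ of the phase space, put
\[\mathcal O(B)=\bigcup_{t\geq0}\Phi^tB,\qquad \cR(B)=\{z\in\La_\vep:W^s(z)\cap\mathcal O(B)\neq\emptyset\}.\]
The set $\cR(B)$ is open in $\La_\vep$. A point $z$ is \emph{recurrent} if $\Phi^{t_n}z\to z$ for some $t_n\to+\infty$. The next statement is proved in Appendix \ref{app}.

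\begin{Pro}\label{rec}
For small $\vep$, recurrent points are dense in $\La_\vep$. If $z\in\cR(B)$ is recurrent, every compact arc of $W^u(z)$ is a uniform limit of arcs contained in $\mathcal O(B)$.
\end{Pro}

\subsection{Melnikov potentials of higher order}
We write the Melnikov potential as a function of the frequency $\om\in\R^m$:
\begin{equation}\label{L1}
L_1(\om,\theta)=-\int_\R P(q^0(t),\theta+t\om)\,dt=\sum_{k\in K_1}\widehat P_k(k\cdot\om)e^{\ii k\cdot\theta},
\end{equation}
where $\widehat P_k(\xi)=-\int_\R P_k(q^0(t))e^{\ii\xi t}dt$. The functions $\widehat P_k$ are holomorphic on the strip $|\operatorname{Im}\xi|\leq\mu$, and there they are exponentially small in $|k|$.

Let $\mathcal E=\frac12p^2+V(q)$. The primary stable and unstable arcs fill two graphs $\mathcal E=\vep w^{s,u}(q,I,\vph;\vep)$. Integrating $\dot{\mathcal E}=-\vep p\,\partial_qP$ gives Melnikov's formula (cf. \cite{DLS06}): locally uniformly as $\vep\to0$,
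\begin{equation}\label{split}
(w^s-w^u)(q^0(-\tau),I,\vph;\vep)\longrightarrow\frac{d}{d\tau}L_1\big(\om(I),\vph+\tau\om(I)\big).
\end{equation}
The two manifolds therefore cross, at least topologically, near the points given by
\[
\Sigma(\om)=\{\theta\in\T^m:\ \tau\mapsto L_1(\om,\theta+\tau\om)\text{ has a strict local extremum at }\tau=0\}.
\]
The set $\Sigma(\om)$ is invariant under translations by $E_1^\perp$, and it depends only on $\om$ modulo $E_1^\perp$.

We call $\om$ \emph{Diophantine} if $|k\cdot\om|\geq\gamma|k|^{-m}$ for some $\gamma>0$ and all $k\in\Z^m\setminus\{0\}$. For such $\om$ and $j\geq2$ define
\begin{equation}\label{Lj}
L_j(\om,\theta)=\sum_{k_1\in K_1,\dots,k_j\in K_j}\widehat P_{k_1}(n_1\cdot\om)\,e^{\ii n_1\cdot\theta}\prod_{l=2}^j\frac{-g_{k_l}\langle k_{l-1},k_l\rangle}{(n_l\cdot\om)^2},
\end{equation}
where $n_l:=k_l+\dots+k_j$. Each $n_l$ belongs to $E_j\setminus E_{j-1}$, so no denominator vanishes. The series is analytic in $\theta$. We write $\nabla L_j$ for the gradient in $\theta$, and consider two conditions on $\om$.
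\begin{itemize}
\item[\bf(H3a)] $\Sigma(\om)\neq\emptyset$. If $a\in\R^m$ and $a\cdot\nabla L_1\geq0$ on $\Sigma(\om)$, then $a\in E_1^\perp+\R\om$.
\item[\bf(H3b)] For $2\leq j\leq N$: if $a\in E_{j-1}^\perp$ and $a\cdot\nabla L_j=0$ on $\Sigma(\om)$, then $a\in E_j^\perp$.
\end{itemize}

\subsection{Perturbative formulas for the scattering maps}
Fix $T$. Let $x$ be a common point of the primary arcs of $W^u(z_-)$ and $W^s(z_+)$. The correspondence $z_-\mapsto z_+$ is the scattering map; we do not need it to be single-valued. Denote the coordinates of $\Phi^tx$ by $(p,q,I,\vph)(t)$, and those of $\Phi^tz_\pm$ by $(p_\pm,q_\pm,I_\pm,\vph_\pm)(t)$. For $\pm t\geq0$ put
\[\Delta(t)=I(t)-I_\pm(t),\qquad y(t)=\int_{\pm\infty}^t\Delta(t')\,dt',\qquad\text{so that}\quad\vph-\vph_\pm=Qy .\]

\begin{Lem}\label{weights}
For $1\leq j\leq N$ we have $\dist(\Delta(t),E_{j-1})+\dist(y(t),E_{j-1})\leq C|\vep|^je^{-\mu|t|}$.
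\end{Lem}
\begin{proof}
Hamilton's equations give
\[
\dot\Delta=-\vep\big[\partial_\vph P(q,\vph)-\partial_\vph P(q_\pm,\vph_\pm)\big]-\vep\int_0^1\nabla^2g(\vph_\pm+\sigma Qy)\,Qy\,d\sigma .
\]
By \eqref{decay}, $|\dot\Delta|\leq C|\vep|e^{-\mu|t|}$. Two integrations from $\pm\infty$ give the case $j=1$. The bracket lies in $E_1$, and $\nabla^2g\,QE_{j-1}\subset E_j$ by \eqref{tri}. Hence $\dist(\dot\Delta,E_j)\leq C|\vep|\dist(y,E_{j-1})$ for $j\geq1$. Two more integrations give the inductive step.
\end{proof}

\begin{Pro}\label{kick}
Let $\om_0=\om(I_0)$ be Diophantine, $1\leq j\leq N$ and $a\in E_{j-1}^\perp$. There is a smooth function $f=a\cdot I+O(\vep)$ of $(I,\vph,\vep)$ with the following property. Along any sequence of points $x$ as above with $\vep\to0$, $\vep\neq0$, and $x\to(p^0(-\tau),q^0(-\tau),I_0,\vph_0)$,
\[
\vep^{-j}\big(f(z_+)-f(z_-)\big)\longrightarrow a\cdot\nabla L_j(\om_0,\vph_0+\tau\om_0).
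\]
\end{Pro}

No relation between $\vep$ and $|I(x)-I_0|$ is required. This is what will allow us to ignore the resonances near $I_0$.

\begin{proof}
Say that a smooth function $F(I,\vph)$ is \emph{of class $l$} if its derivatives of positive order are bounded and it is invariant under $(I,\vph)\mapsto(I+b,\vph+Qb')$ for all $b,b'\in E_{l-1}$. By Lemma \ref{weights}, such a function satisfies
\begin{equation}\label{class}
|F(\Phi^tx)-F(\Phi^tz_\pm)|\leq C|\vep|^le^{-\mu|t|}\sup|dF|,\qquad \pm t\geq0,
\end{equation}
where the supremum is taken over the $C|\vep|$-neighborhood of $(I_\pm,\vph_\pm)(t)$.

Let $\chi$ be a smooth even function that vanishes near $0$ and equals $1$ outside $[-\frac12,\frac12]$. Put $\delta_n(\xi)=\chi(|n|^m\xi/\gamma)/\xi$, where $\gamma$ is a Diophantine constant for $\om_0$. Each derivative of $\delta_n$ is bounded by a constant times a power of $|n|$, and $\delta_n(\xi)=1/\xi$ near $\xi=n\cdot\om_0$. Set $f=\sum_{l=1}^j\vep^{j-l}f_l$, where $f_j=a\cdot I$ and, for $l<j$,
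\begin{equation}\label{fl}
f_l=\sum(a\cdot k_j)\,g_{k_{l+1}}\,\delta_{n_{l+1}}(n_{l+1}\cdot\om)\,e^{\ii n_{l+1}\cdot\vph}\prod_{i=l+2}^jg_{k_i}\langle k_{i-1},k_i\rangle\,\delta'_{n_i}(n_i\cdot\om).
\end{equation}
Here $\om=\om(I)$, and the sum is over $k_{l+1}\in K_{l+1},\dots,k_j\in K_j$.

By \eqref{tri}, $f_l$ is of class $l$. For the same reason, a derivative in $I$ along a vector $b\in E_l$ acts only on the factor $\delta_{n_{l+1}}$, which it replaces by $\langle b,k_{l+1}\rangle\delta'_{n_{l+1}}$. Since $\partial_\vph P$ takes values in $E_1$, the derivative of $f$ along the flow is
\begin{equation}\label{fdot}
\dot f=\sum_{l=1}^{j-1}\vep^{j-l}\big[\om\cdot\partial_\vph f_l-\partial_If_{l+1}\cdot\nabla g\big]-\vep^j\partial_If_1\cdot\nabla g-\vep^j\partial_If_1\cdot\partial_\vph P .
\end{equation}

Consider the harmonics $k$ of $g$ in the $l$-th bracket. Those in $E_l$ contribute nothing. Those outside $E_l\cup K_{l+1}$ satisfy $\langle k,E_l\rangle=\{0\}$, so they contribute a function of class $l+1$. Those in $K_{l+1}$ combine with $\om\cdot\partial_\vph f_l$ into a function $R_l$ of class $l$. It is given by \eqref{fl} with $\delta_{n_{l+1}}(\xi)$ replaced by $\ii(\xi\delta_{n_{l+1}}(\xi)-1)$. Each term of $R_l$ vanishes near $\{I=I_0\}$, so $dR_l=0$ on that set.

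We now insert \eqref{fdot} into the identity
\[
f(z_+)-f(z_-)=\int_{-\infty}^0\big[\dot f(\Phi^tx)-\dot f(\Phi^tz_-)\big]dt+\int_0^\infty\big[\dot f(\Phi^tx)-\dot f(\Phi^tz_+)\big]dt .
\]
By \eqref{class}, the parts of class $l+1$ contribute $O(\vep^{j+1})$, and so does $\vep^j\partial_If_1\cdot\nabla g$. For each fixed $t$ we have $I_\pm(t)\to I_0$. Hence, by \eqref{class} and dominated convergence, $\vep^{j-l}R_l$ contributes $o(\vep^j)$. By \eqref{decay} and $P(0,\cdot)=0$, the contribution of the last term of \eqref{fdot}, divided by $\vep^j$, tends to
\[
-\int_\R\partial_If_1(I_0,\theta+t\om_0)\cdot\partial_\vph P(q^0(t),\theta+t\om_0)\,dt,\qquad\theta=\vph_0+\tau\om_0 .
\]
Expanding $P$, and using \eqref{fl} and $a\cdot k_j=a\cdot n_1$, we see that this equals $a\cdot\nabla L_j(\om_0,\theta)$.
\end{proof}

\subsection{Geometric construction of the diffusing orbits}

\begin{The}\label{mechanism}
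Let $U$ be irreducible. The set of all $I_0$ for which $\om(I_0)$ is Diophantine and satisfies {\bf(H3a)}, {\bf(H3b)} is contained in a diffusion domain.
\end{The}

Fix such a point $I_0$, and write $\om_0=\om(I_0)$ and $\Sigma=\Sigma(\om_0)$. Choose a basis of $\R^m$ modulo $E_1^\perp+\R\om_0$, and say that its vectors have order $1$. For $2\leq j\leq N$ choose a basis of $E_{j-1}^\perp$ modulo $E_j^\perp$, and say that its vectors have order $j$. Since $E_N=\R^m$, we obtain vectors $a_1,\dots,a_{m-1}$ that form a basis of $\R^m$ together with $\om_0$. Let $j_\alpha$ be the order of $a_\alpha$, and let $f^\alpha$ be the function given by Proposition \ref{kick}. Put
\[
u=\big(\vep^{-j_\alpha}f^\alpha\big)_{\alpha=1}^{m-1},\qquad v(\theta)=\big(a_\alpha\cdot\nabla L_{j_\alpha}(\om_0,\theta)\big)_{\alpha=1}^{m-1}.
\]

\begin{Lem}\label{span}
For every unit vector $\xi\in\R^{m-1}$ there is $\theta\in\Sigma$ with $\xi\cdot v(\theta)>0$.
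\end{Lem}
\begin{proof}
Otherwise $\sum_jb_j\cdot\nabla L_j\leq0$ on $\Sigma$, where $b_j=\sum_{j_\alpha=j}\xi_\alpha a_\alpha$. The set $\Sigma$ is a union of cosets of the subtorus tangent to $E_1^\perp$. For $j\geq2$ the harmonics of $L_j$ lie in $E_j\setminus E_{j-1}$. So they restrict to non-trivial characters of this subtorus, and different $j$ give different characters.

Averaging over cosets gives $b_1\cdot\nabla L_1\leq0$ on $\Sigma$, hence $b_1=0$ by {\bf(H3a)}. The remaining sum has a sign and zero mean on each coset, so it vanishes on $\Sigma$. Then each of its terms vanishes on $\Sigma$. By {\bf(H3b)} every $b_j$ is zero, contradicting $\xi\neq0$.
\end{proof}

\begin{Lem}\label{step}
There are $c,C,r,\vep_0>0$ with the following property. Let $0<|\vep|<\vep_0$, let $B$ be open, and let $z\in\cR(B)$ be recurrent with $|I(z)-I_0|<r$. For every unit vector $\xi$ there is a recurrent $z'\in\cR(B)$ such that
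\begin{equation}\label{three}
|I(z')-I(z)|<C|\vep|,\qquad|u(z')-u(z)|<C,\qquad\xi\cdot\big(u(z')-u(z)\big)>c .
\end{equation}
\end{Lem}
\begin{proof}
By compactness, it is enough to treat $(\vph(z),\xi)$ near a given $(\vph_0,\xi_0)$. The line $\vph_0+\R\om_0$ is dense in $\T^m$, and strict extrema of $L_1$ persist on nearby parallel lines. So Lemma \ref{span} gives $\tau_0$ with $\vph_0+\tau_0\om_0\in\Sigma$ and $\xi_0\cdot v(\vph_0+\tau_0\om_0)>0$. Choose $c>0$ and a compact interval $J$ around $\tau_0$ such that $\xi_0\cdot v(\vph_0+\tau\om_0)>2c$ on $J$, and such that the right side of \eqref{split} at $(I_0,\vph_0)$ has opposite signs at the ends of $J$. Take $T$ with $J\subset(-T,T)$.

Let $(I(z),\vph(z),\xi,\vep)$ be close enough to $(I_0,\vph_0,\xi_0,0)$. Let $\Gamma$ be the part of the primary arc of $W^u(z)$ that corresponds to $J$. By \eqref{split}, its ends lie on opposite sides of the graph $\mathcal E=\vep w^s$. By Lemma \ref{weights} and Proposition \ref{kick}, each point of $\Gamma$ on this graph lies in a leaf $W^s(z_+)$ such that $z'=z_+$ satisfies \eqref{three}.

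Now fix $z$ and $\vep$. By Proposition \ref{rec}, $\Gamma$ is a limit of arcs in $\mathcal O(B)$. These arcs cross the graph, and a subsequence of the crossing points converges to a point of $\Gamma$. Hence some point of $\cR(B)$ satisfies \eqref{three}. These conditions are open, so we can take the point recurrent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mechanism}]
\textbf{Step 1: motion near $I_0$.} After reducing $r$, the map $I\mapsto(a_1\cdot I,\dots,a_{m-1}\cdot I,h(I))$ is a chart on $\{|I-I_0|<r\}$. Let $\cB(I_0)$ be a ball in this chart, centered at $I_0$ and relatively compact in its domain. Let $I',I''\in\cB(I_0)\cap\{h=h_0\}$. Let $B$ be an open set on which $\HH_\vep=h_0+O(\vep)$, so that $h=h_0+O(\vep)$ on $\cR(B)$. Suppose that $\cR(B)$ contains a recurrent point $z$ with $I(z)=I'+O(\vep)$. We claim that it contains one with action $I''+O(\vep)$.

On the segment from $u(z)$ to $(\vep^{-j_\alpha}a_\alpha\cdot I'')_\alpha$, mark finitely many points at consecutive distances at most $1$, including the ends. Let $w$ be the next marked point. While the current value of $u$ satisfies $|u-w|\geq C^2/c$, apply Lemma \ref{step} with $\xi=(w-u)/|w-u|$. The new value $u'$ satisfies
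\[|u'-w|^2\leq|u-w|^2-2c|u-w|+C^2\leq|u-w|^2-C^2 .\]
After finitely many steps $|u-w|<C^2/c$, and we pass to the next marked point.

Throughout, $u$ stays within $1+C^2/c$ of the segment. Since $a_\alpha\cdot I=\vep^{j_\alpha}u_\alpha+O(\vep)$, the action stays $O(\vep)$-close to the segment $[I',I'']$ of the chart. In particular, Lemma \ref{step} remains applicable. This proves the claim, with a final error that does not depend on the initial one.

\textbf{Step 2: itineraries.} Let $\cG$ be the union of the sets $\cB(I_0)$. Let $\cK$ be a compact subset of a component of $\cG\cap\{h=h_0\}$. It is covered by finitely many sets $\cB(I_0)\cap\{h=h_0\}$ with connected union. So the claim holds for all $I',I''\in\cK$, with uniform constants.

Let $B_1$ be a small ball around a point of $\La_\vep$ with action $I^1$. Given $B_n$, we obtain a recurrent $z_n\in\cR(B_n)$ with $I(z_n)=I^n+O(\vep)$. The orbit of some $x_n\in B_n$ meets $W^s(z_n)$. As $z_n$ is recurrent, $\dist(\Phi^{t_n}x_n,z_n)<|\vep|$ for some $t_n>t_{n-1}$. This inequality persists on a ball $B_{n+1}\ni x_n$ with closure in $B_n$. Since $z_n\in\cR(B_{n+1})$, the construction continues. Any point of $\bigcap_nB_n$ has the required trajectory.
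\end{proof}

\section{Proof of main result}\label{sec:proof}

It remains to verify {\bf(H3a)} and {\bf(H3b)} for almost every $\om$, without changing $U$. We assume $E_1\neq\{0\}$. One cannot simply use analytic continuation in $\om$, because the poles of the terms of \eqref{L1} may accumulate on $\R^m$. We use the following facts instead.

\begin{Lem}\label{basic}
\begin{enumerate}
\item[\rm(i)] $L_1$ is $C^\infty$. For fixed $\om$, the function $L_1(\varrho\om,\theta)$ is holomorphic for $(\varrho,\theta)$ in a complex neighborhood of $\{1\}\times\T^m$.
\item[\rm(ii)] For $k\in K_1$, the function $\widehat P_k$ does not extend to an entire function.
\item[\rm(iii)] If $\om$ is non-resonant, $t\mapsto\partial_\vph P(q^0(t),\theta+t\om)$ is not identically zero.
\end{enumerate}
\end{Lem}
\begin{proof}
The equation $\dot q=\sqrt{-2V(q)}$ is analytically linearizable at both ends of the separatrix. So, for large $|t|$, $q^0(t)$ is an analytic function of $e^{-\lambda|t|}$ with a simple zero modulo $2\pi$. Smoothness of $L_1$ follows by differentiating \eqref{L1} under the integral. The rest of (i) follows from
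\[L_1(\varrho\om,\theta)=-\varrho^{-1}\int_\R P(q^0(t/\varrho),\theta+t\om)\,dt .\]

For (ii), we have $P_k(q^0(t))=ce^{-n\lambda t}+O(e^{-(n+1)\lambda t})$ as $t\to+\infty$, with $c\neq0$ and $n\geq1$. Thus the part of $\widehat P_k$ coming from $t>0$ has a pole at $-\ii n\lambda$. The part coming from $t<0$ is holomorphic in the lower half-plane.

For (iii), write $\partial_\vph P=q^nF(\vph)+O(q^{n+1})$ with $F\not\equiv0$. If the function vanished identically, $F(\theta+t\om)$ would tend to $0$ as $t\to-\infty$. This is impossible along a dense half-line.
\end{proof}

\begin{The}\label{H3a}
Condition {\bf(H3a)} holds for almost every $\om\in\R^m$.
\end{The}

By Lemma \ref{basic}(ii), $L_1(\om,\cdot)$ is non-constant for almost every $\om$. If $\om$ is also non-resonant, then $L_1(\om,\cdot)$ is non-constant on every segment parallel to $\om$, so its maximum points belong to $\Sigma(\om)$. This proves the theorem when $\dim E_1=1$. In general, use as angles the $k\cdot\theta$ with $k$ in a basis of $E_1\cap\Z^m$. This reduces the theorem to the case $E_1=\R^m$, $m\geq2$, which we assume until it is proved.

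Fix a non-resonant $\om$ for which $L=L_1(\om,\cdot)$ is non-constant and {\bf(H3a)} fails. So there is a vector $a\notin\R\om$ with
\begin{equation}\label{onesided}
a\cdot\nabla L\geq0\quad\text{on }\Sigma(\om).
\end{equation}
We call the direction $\om$ \emph{vertical}, and denote by $\Pi$ the projection onto $\R^m/\R\om$. Condition \eqref{onesided} is used through the following observation.
\begin{itemize}
\item[$(*)$] Suppose that, for $s$ in an interval, the maximum of $\tau\mapsto L(\theta+sa+\tau\om)$ over a fixed compact interval is attained only at interior points. Then this maximum is non-decreasing in $s$. The same holds for the minimum.
\end{itemize}
Indeed, the extreme value is Lipschitz in $s$. Where it is differentiable, its derivative equals $a\cdot\nabla L$ at a point of $\Sigma(\om)$.

The next lemma says that sets of maxima are unions of graphs over rational subtori.

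\begin{Lem}\label{tori}
Let $A$ be a linear subspace containing $a$ and $\om$, let $\Gamma$ be a subgroup of $A\cap2\pi\Z^m$, and let $X=(\theta_0+A)/\Gamma$. Let $Z\subset X$ be a compact set which is the set of maximum points of $L$ on some neighborhood of $Z$. For every $z\in Z$ there are
\begin{itemize}
\item a subgroup $\Gamma'\subset\Gamma$ whose span $A'$ satisfies $\om\notin A'$ and $a\in A'+\R\om$,
\item a continuous $\Gamma'$-periodic function $\tau:A'\to\R$ with $\tau(0)=0$, and a number $\delta>0$,
\end{itemize}
such that, for $b\in A'$ and $|t|\leq\delta$, the point $z+b+(\tau(b)+t)\om$ lies in $Z$ if and only if $t=0$.
\end{Lem}
\begin{proof}
The set $Z$ contains no vertical segment. By compactness this implies:
\begin{itemize}
\item[$(**)$] a path in $Z$ has small diameter, uniformly, if the image under $\Pi$ of its lift has small diameter.
\end{itemize}

We first construct a semiflow on $Z$. Let $y\in Z$. In the plane $\{y+sa+\tau\om\}$, the germ of $Z$ at $y$ is a proper real analytic set. It consists of an even number of half-branches, each a graph over $s>0$ or over $s<0$. By $(*)$ for maxima, there is at least one over $s>0$. Suppose there were two. The minimum of $L$ on the vertical segment between them would be less than $L(y)$ for $s>0$, and would tend to $L(y)$ as $s\downarrow0$. This contradicts $(*)$ for minima. So there is exactly one half-branch over $s>0$, and at least one over $s<0$.

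By $(**)$, half-branches can be followed for all $s$ in either direction. We obtain a semiflow $\phi_s(y)=y+sa+\tau(s,y)\om$, $s\geq0$, by surjective maps of $Z$. These maps are continuous, by $(**)$, the Arzel\`a--Ascoli theorem and forward uniqueness.

As a compact analytic set, $Z$ is locally path connected \cite{Lo}. So nearby points $y,y'$ are joined by a small path in $Z$. The map $\phi_s$ changes the projection of this path only by a translation. By $(**)$, the family $(\phi_s)_{s\geq0}$ is therefore equicontinuous. For the equivalent metric $\sup_s\dist(\phi_sy,\phi_sy')$, the maps $\phi_s$ are $1$-Lipschitz and onto, so they are isometries of the compact space $Z$. Their closure is a compact connected abelian group $\mathcal T$. For $y,y'\in Z$ close enough,
\begin{equation}\label{transl}
\Pi(\phi y'-\phi y)=\Pi(y'-y)\qquad\text{for all }\phi\in\mathcal T,
\end{equation}
where differences of nearby points are read as small vectors.

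The point $z$ is isolated in $Z$ on its vertical line. By \eqref{transl}, the same holds uniformly for all points of the orbit $Y=\mathcal Tz$. This gives $\delta$.

The orbit $Y$ is a compact connected abelian group with identity $z$. By \eqref{transl}, the map $y\mapsto\Pi(y-z)$ is an injective local homomorphism from $Y$ to a vector space. Hence $Y$ has no small subgroups, so it is a torus. Lift its exponential map to a continuous map $x\mapsto z+\beta(x)$, with $\beta(x)\in A$ and $\beta(0)=0$. By \eqref{transl}, $\Pi\beta$ is linear and injective. For $x_0$ in the lattice $\ker\exp$ we have $\beta(x+x_0)-\beta(x)=\beta(x_0)\in\Gamma$. Let $\beta_0$ be the linear map that agrees with $\beta$ on this lattice. Then $\beta-\beta_0$ is vertical and periodic. Take $\Gamma'=\beta(\ker\exp)$, and define $\tau$ by $\beta=\beta_0+(\tau\circ\beta_0)\om$. Finally, $\Pi a\in\Pi A'$ because the orbit $\phi_sz$ lies in $Y$.
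\end{proof}

\begin{proof}[Proof of Theorem \ref{H3a}]
\textbf{Step 1: a null set of frequencies.} Let $D=\om\cdot\partial_\theta$. For $n\geq1$ the set
\[S_n=\{(\om,\theta):D^nL_1=0,\ D^{n+1}L_1\neq0\}\]
is a smooth hypersurface, and its projection to $\om$ is a submersion. Denote its fibers by $S_n(\om)$. A smooth function is flat, that is, it vanishes to infinite order, at every density point of its zero set. By Fubini's theorem, almost every $\om$ therefore has the following property. For all $n\geq1$ and $k\in\Z^m$, the restrictions of $DL_1$ and $k\cdot\nabla L_1$ to $S_n$ are flat at almost every point of $S_n(\om)$ where both vanish. We show that \eqref{onesided} is impossible for such $\om$.

\textbf{Step 2: a hypersurface of ridges.} Apply Lemma \ref{tori} to a global maximum point $z$ of $L$ on $\T^m$. By restricting $\tau$, we may assume that no smaller rational subspace $A''\subset A'$ satisfies $a\in A''+\R\om$. Fix a non-zero $k\in A'\cap\Z^m$.

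By a \emph{ridge} we mean a curve $x_2\mapsto\theta+\psi(x_2)\om+x_2k$ with two properties. First, $\psi$ is continuous and has a period in $2\pi\Z$. Second, $L$ is constant on the curve and strictly smaller at all other nearby points of the plane $\theta+\R\om+\R k$.

For small $\eta\in\R^m$, let $Z_\eta$ be the set of maximum points of $L$ on the compact set
\[\{z+\eta+b+(\tau(b)+t)\om:\ b\in A',\ |t|\leq\delta\}/\Gamma' .\]
It avoids the boundary $|t|=\delta$, because $Z_0$ does. So Lemma \ref{tori} applies to $Z_\eta$, with $A=A'+\R\om$. By minimality, the subspace it produces is again $A'$. Hence every point of $Z_\eta$ lies on a ridge, and $Z_\eta$ meets the vertical line through $z+\eta$.

Let $\mathcal Z\subset\T^m$ be the image of the union of the $Z_\eta$, for $\eta$ in a small closed ball. This set is compact, it is contained in $\bigcup_nS_n(\om)$, and $\mathcal Z+\R\om$ has non-empty interior. By Baire's theorem, $\mathcal Z$ contains an open disc $\mathcal D$ of some $S_n(\om)$. The functions $DL_1$ and $k\cdot\nabla L_1$ vanish on $\mathcal D$. By Step 1 and continuity, their restrictions to $S_n$ are flat at every point of $\mathcal D$.

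\textbf{Step 3: moment conditions.} Take two points $\theta$ and $\theta+t\om$ of $\mathcal D$, and put
\[
\ell(\xi,x)=L_1\big((1+\xi_1)\om+\xi_2k,\ \theta+x_1\om+x_2k\big),\qquad\xi,x\in\R^2 .
\]
Each term of \eqref{L1}, and hence $\ell$, satisfies John's equation $\ell_{\xi_2x_1}=\ell_{\xi_1x_2}$. Near the two points, $S_n$ is given by smooth graphs $x_1=\psi_0(\xi,x_2)$ and $x_1=\psi_1(\xi,x_2)$. The restrictions of $\ell_{x_1}$ and $\ell_{x_2}$ to these graphs are flat along $\xi=0$. For $j\geq0$ define
\[
\alpha_j(\xi,x_2)=\int_{\psi_0}^{\psi_1}x_1^j\,\ell_{x_1}\,dx_1,\qquad\beta_j(\xi,x_2)=\int_{\psi_0}^{\psi_1}x_1^j\,\ell_{x_2}\,dx_1 .
\]
Write $\simeq$ for equality modulo functions flat along $\xi=0$. All the boundary terms in the following computation are flat. John's equation gives $\partial_{\xi_1}\beta_j\simeq\partial_{\xi_2}\alpha_j$, and integration by parts gives $\partial_{x_2}\alpha_j\simeq-j\beta_{j-1}$. Hence $\partial_{\xi_1}\partial_{x_2}\beta_j\simeq-j\,\partial_{\xi_2}\beta_{j-1}$, where the right side is zero for $j=0$. By induction,
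\[(\partial_{\xi_1}\partial_{x_2})^{j+1}\beta_j\simeq0 .\]
Consequently, for $i>j$, the function $\Theta(x_2)=\partial_{\xi_1}^i\beta_j(0,x_2)$ is a polynomial near $x_2=0$.

We claim that $\Theta$ is constant. From now on $\xi_2=0$. By Lemma \ref{basic}(i), $\ell$ is then analytic in $(\xi_1,x)$, and $\psi_0,\psi_1$ solve $\partial_{x_1}^n\ell=0$. By the chain rule,
\begin{equation}\label{Theta}
\Theta(x_2)=M(\psi_1(0,x_2),x_2)-M(\psi_0(0,x_2),x_2),
\end{equation}
where
\[
M=\Big(\partial_{\xi_1}-\frac{\partial_{\xi_1}\partial_{x_1}^n\ell}{\partial_{x_1}^{n+1}\ell}\,\partial_{x_1}\Big)^i\int_0^{x_1}y^j\,\ell_{x_2}(\xi,y,x_2)\,dy\ \Big|_{\xi=0}.
\]
The function $M$ is an analytic function on $\R^2$ divided by a power of $\partial_{x_1}^{n+1}\ell$. It is $2\pi$-periodic in $x_2$.

At $\xi=0$, the function $\ell$ is constant along each of the two graphs. So these graphs are pieces of ridges, and $\psi_0(0,\cdot)$, $\psi_1(0,\cdot)$ extend to periodic functions on $\R$. A ridge is locally a whole level set of an analytic function, and it is a graph over $x_2$. Near each $x_2^*$ it is therefore a single Puiseux branch, on which $x_1$ is analytic in a real root $(x_2-x_2^*)^{1/d}$ with $d$ odd. Thus the identity principle holds along the ridges, and the right side of \eqref{Theta} is locally meromorphic in such a root. It follows that this periodic function agrees with our polynomial on all of $\R$, away from a discrete set. This proves the claim.

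The function $\partial_{x_2}\beta_j$ is analytic in $\xi_1$, and by the claim its Taylor coefficients of order greater than $j$ vanish. Its boundary terms are analytic and flat in $\xi_1$, hence zero. We conclude that, at $\xi_2=x_2=0$,
\begin{equation}\label{poly}
\int_{\psi_0}^{\psi_1}x_1^j\,\ell_{x_2x_2}\,dx_1\quad\text{is a polynomial in $\xi_1$ of degree at most }j .
\end{equation}

\textbf{Step 4: an entire Fourier coefficient.} Since $E_1=\R^m$, there is $k'\in K_1$ with $k\cdot k'\neq0$. Put $\kappa=k'\cdot\om\neq0$. Fix a smaller closed disc in $\mathcal D$. A half-line $\theta+\R_+\om$ meets it at times $t_1<t_2<\cdots$, whose gaps are bounded above and below.

Apply Step 3 to each pair of consecutive points. By Lemma \ref{basic}(i) and the implicit function theorem, there are $r,C>0$, independent of the pair, such that the integral in \eqref{poly} is holomorphic and bounded by $C^{j+1}$ for $|\xi_1|\leq r$. Being a polynomial of degree at most $j$, it is bounded by $C^{j+1}(1+|\xi_1|/r)^j$ on all of $\mathbb C$. We multiply by $(-\ii\kappa)^j/j!$ and sum over $j$. This shows that
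\[\int_{\psi_0}^{\psi_1}e^{-\ii\kappa x_1}\,\ell_{x_2x_2}\,dx_1\]
extends to an entire function of $\xi_1$. It is bounded by $C'e^{C'|\xi_1|}$, with $C'$ independent of the pair.

Moving the origin of $x_1$ back to $\theta$ multiplies each of these integrals by a constant of modulus one. Add the first $n'$ of them and divide by $t_{n'}$. This gives a locally bounded sequence of entire functions. For small real $\xi_1$, it converges as $n'\to\infty$ to the mean value of $e^{-\ii\kappa x_1}\ell_{x_2x_2}$ along the half-line, which is
\[-(k\cdot k')^2\,e^{\ii k'\cdot\theta}\,\widehat P_{k'}\big((1+\xi_1)\kappa\big).\]
By Montel's theorem, $\widehat P_{k'}$ extends to an entire function. This contradicts Lemma \ref{basic}(ii).
\end{proof}

We return to a general $E_1\neq\{0\}$ and treat the higher orders. We use Privalov's uniqueness theorem \cite{Ko}: a function holomorphic in a strip vanishes identically if it has non-tangential limit zero on a boundary set of positive measure. For its use in small divisor problems, see \cite{MS}.

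\begin{The}\label{H3b}
Condition {\bf(H3b)} holds for almost every $\om\in\R^m$.
\end{The}
\begin{proof}
We argue by induction on $j\geq2$. For $k\in K_j$, let $L_j^k$ be the part of \eqref{Lj} with $k_j\in k+E_{j-1}$. Let $a\in E_{j-1}^\perp$ satisfy $a\cdot\nabla L_j=0$ on $\Sigma(\om)$. Taking Fourier coefficients along the subtorus tangent to $E_{j-1}^\perp$, we get $(a\cdot k)L_j^k=0$ on $\Sigma(\om)$. So it suffices to show that, for each $k\in K_j$ and almost every $\om$, the function $L_j^k$ does not vanish identically on $\Sigma(\om)$. The set of such $\om$ is measurable, being the projection of a Borel set.

Choose $w\in E_{j-1}^\perp$ with $k\cdot w=1$. Let $\om$ be Diophantine, and suppose that it satisfies {\bf(H3a)} and the conditions of order less than $j$. For real $\zeta$ we have $\Sigma(\om+\zeta w)=\Sigma(\om)$. For $\theta\in\Sigma(\om)$ consider
\[
\Xi(\zeta)=\sum_{k_j\in k+E_{j-1}}\widehat P_{k_1}(n_1\cdot\om+\zeta)\,e^{\ii n_1\cdot\theta}\prod_{l=2}^j\frac{-g_{k_l}\langle k_{l-1},k_l\rangle}{(n_l\cdot\om+\zeta)^2},
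\]
where, as before, the sum runs over $k_l\in K_l$. This function is holomorphic for $0<\operatorname{Im}\zeta<\mu$. In a non-tangential cone at a real point $\zeta_0$, we have $|x+\zeta|\geq c|x+\zeta_0|$ for all real $x$. So, whenever $\om+\zeta_0w$ is Diophantine, the non-tangential limit of $\Xi$ at $\zeta_0$ is $L_j^k(\om+\zeta_0w,\theta)$. By the theorems of Privalov and Fubini, it remains to find, for almost every $\om$, a point $\theta\in\Sigma(\om)$ for which $\Xi\not\equiv0$.

Take $\zeta=-k\cdot\om+\ii\eta$ with $\eta\downarrow0$. For $2\leq l<j$, \eqref{tri} gives $\langle n_l-k,E_{l-1}\rangle=\langle k_l,E_{l-1}\rangle\neq\{0\}$. So $n_l\neq k$, and the $l$-th denominator is controlled by the Diophantine condition. For $l=j$, the ratio $(\ii\eta)^2/(n_j\cdot\om+\zeta)^2$ has modulus at most $1$. It equals $1$ if $k_j=k$, and tends to $0$ otherwise. By dominated convergence,
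\begin{equation}\label{residue}
(\ii\eta)^2\,\Xi(-k\cdot\om+\ii\eta)\longrightarrow\ii\,g_k\,e^{\ii k\cdot\theta}\,Qk\cdot\nabla L_{j-1}(\om,\theta).
\end{equation}
Here $Qk\in E_{j-2}^\perp\setminus E_{j-1}^\perp$. If $j\geq3$, the limit \eqref{residue} is non-zero for some $\theta\in\Sigma(\om)$, by the induction hypothesis. If $j=2$, the same follows from {\bf(H3a)}, unless $\om\in E_1^\perp+\R Qk$. This exception is a null set when $\dim E_1\geq2$.

There remains the case $j=2$, $E_1=\R k_0$. Take any $\theta\in\Sigma(\om)$, and write $\partial_\vph P(q^0(t),\theta+t\om)=F(t)k_0$. Put
\[
y(t)=\int_{-\infty}^t(t-t')F(t')\,dt',\qquad G(t)=\sum_{k'\in K_2\cap(k+E_1)}\ii\,g_{k'}\langle k_0,k'\rangle\,e^{\ii k'\cdot(\theta+t\om)} .
\]
For $0<\operatorname{Im}\xi<\mu$ we have $\int ye^{\ii\xi t}dt=-\xi^{-2}\int Fe^{\ii\xi t}dt$. Therefore
\[\Xi(\zeta)=\int_\R y(t)G(t)e^{\ii\zeta t}dt .\]
The functions $y$ and $G$ are real analytic. The first is non-zero by Lemma \ref{basic}(iii), and the second because its frequencies are distinct. So $yG\not\equiv0$, and hence $\Xi\not\equiv0$.
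\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{periodic}]
Let $U$ be irreducible. By Theorems \ref{H3a} and \ref{H3b}, almost every $\om$ is Diophantine and satisfies {\bf(H3a)}, {\bf(H3b)}. In the autonomous case $I\mapsto\om(I)$ is a linear isomorphism, so Theorem \ref{mechanism} gives Theorem \ref{main}(i). In the time-periodic case $\om(I)=(I_1,\dots,I_{m-1},\nu)$, and the functions $L_j$ involve $\nu$ only through $\om$. So Theorem \ref{periodic} follows from Theorem \ref{mechanism} and Fubini's theorem.

Now let $U$ be reducible, in the autonomous case. The harmonics of $P$ lie in $E$, and those of $g$ lie in $E\cup E'$. So $U=U_E(q,\vph)+g'(\vph)$, where the two terms have harmonics in $E$ and $E'$ respectively. Then
\[\pi\dot I=-\vep\,\partial_\vph U_E,\qquad\pi'\dot I=-\vep\nabla g',\qquad k\cdot\dot\vph=\langle k,I\rangle .\]
This gives the splitting and the first integral. In particular, $h(\pi'I)$ varies only by $O(\vep)$ along any trajectory. If $E\neq\{0\}$, this function is not constant on any open subset of an ellipsoid $\{h=h_0\}$, $h_0>0$. So there is no non-empty diffusion domain.
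\end{proof}

\begin{proof}[Proof of Corollaries \ref{drift} and \ref{network}]
Let $(k^i)$ be a basis of $E\cap\Z^m$, and write $\pi I=\sum J_ik^i$. The variables $(p,q,J_i,k^i\cdot\vph)$ obey an autonomous system of the form \eqref{ham}. Its matrix is $(\langle k^i,k^l\rangle)$, and its potential is irreducible. If $\dim E\geq2$, it has a dense diffusion domain. Joining two distinct nearby points of one energy level of this domain gives Corollary \ref{drift}.

In Corollary \ref{network}, $E_j$ is spanned by the coordinate vectors of the vertices at graph distance at most $j$ from the vertex $0$. So $U$ is irreducible when the graph is connected.
\end{proof}

\appendix
\section{Proof of Proposition \ref{rec}}\label{app}

\subsection{Recurrence}
The symplectic form restricts to $dI\wedge d\vph+O(\vep^2)$ on $\La_\vep$. So the flow on $\La_\vep$ preserves a volume comparable to the Lebesgue measure in $(I,\vph)$. In the autonomous case the invariant sets $\La_\vep\cap\{|\HH_\vep|\leq c\}$ are compact, and Poincar\'e's theorem applies.

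In the time-periodic case we use the following theorem of Giorgilli and Zehnder \cite{GZ}. Consider $\frac12|y|^2+\mathcal V(x,t)$ with $x\in\T^m$, where $\mathcal V$ is real analytic and bounded on a complex strip. Then there are $b,\rho_*>0$ such that $|y(t)-y(0)|\leq\rho$ whenever $\rho\geq\rho_*$ and $|t|\leq\exp(\rho^b)$.

We apply this to $y=(p,I_1,\dots,I_{m-1})$, and bound $I_m$ by the conservation of $\HH_\vep$. It follows that the first $n$ iterates of a bounded subset of $\La_\vep$ under $\Phi^1$ lie in a set of volume $O((\log n)^C)$. So no set of positive volume has pairwise disjoint iterates. Thus $\Phi^1$ is conservative on $\La_\vep$, and almost every point is recurrent.

\subsection{Accumulation on the unstable leaves}
This is the usual inclination argument; compare \cite{GLS,Sa}. On a uniform neighborhood of $\La_\vep$ there is a narrow cone field around the unstable direction. It is forward invariant, and its vectors expand at rate at least $\mu$, which exceeds the rates tangent to $\La_\vep$.

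Let $x\in W^s(z)\cap\mathcal O(B)$. Let $\Gamma\subset\mathcal O(B)$ be a short arc through $x$, transverse to the stable manifold of $\La_\vep$. After shortening $\Gamma$, some image $\Phi^{t_0}\Gamma$ is tangent to the cone field. For large $t$, the curve $\Phi^t\Gamma$ then contains an arc $\Gamma_t$ of fixed length, centered at $\Phi^tx$ and tangent to the cone field. The length of $\Phi^{-t'}\Gamma_t$ is at most $Ce^{-\mu t'}$ for $0\leq t'\leq t-t_0$.

Let $\Phi^{t_n}z\to z$ with $t_n\to+\infty$, and fix $T'>0$. A subsequence of the arcs $\Gamma_{t_n-T'}$ converges to an arc through $\Phi^{-T'}z$ that contracts at rate $\mu$ for all negative times. This limit is a neighborhood of $\Phi^{-T'}z$ in its unstable leaf, of size independent of $T'$. For $T'$ large, its image under $\Phi^{T'}$ contains any given compact arc of $W^u(z)$. \qed

\end{document}
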